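\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\Kbar{\overline{\mathbb{K}}{}}
\def\L{\mathbb{L}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\NEXP{\mathsf{NEXP}}
\def\coNEXP{\mathsf{coNEXP}}
\def\HZ{\mathsf{Z}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The complexity of solving polynomial systems\\ modulo every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F_1,\dots,F_s$ be in $\Z[X_1,\dots,X_n]$, of degree at most $d$. In 1967, Ax proved that one can decide whether they have a common zero modulo every prime. His method, like later algorithms over large finite fields, passes to a singular locus up to $n$ times, and the usual degree bounds for this process are doubly exponential in $n$.

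We replace it by a decomposition of singly exponential size, computed with Chow forms, and we bound its primes of bad reduction. We then show that Ax's problem is $\coNEXP$-complete. Hardness is unconditional; membership uses a fixed zero-free half-plane for Dedekind zeta functions, as given by the Generalized Riemann Hypothesis. Unconditionally, we also obtain a Las Vegas algorithm that decides solvability over $\F_q$ in expected time $(2nd)^{O(n^4)}(s\log q)^{O(1)}$.
\end{abstract}

\section{Introduction}

Take nonzero polynomials $F_1,\dots,F_s$ in $\Z[X_1,\dots,X_n]$. If they have a common zero in $\Z^n$, they have one modulo every prime. Ax~\cite{Ax67} proved that this necessary condition is decidable, even though it involves infinitely many primes. We refer to this decision problem as \emph{Ax's problem}, and our goal is to determine its complexity.

The answer at a large prime $p$ is not determined by the irreducible components of $V=V(F_1,\dots,F_s)$ and their fields of definition. An absolutely irreducible component defined over $\F_p$ always gives solutions. If there is none, solutions may still lie where conjugate components meet, as the origin does on $X_1^2+X_2^2=0$. The classical remedy is to start again with these intersections, or with the singular locus. Each round can raise the degree bounds to a power, and there can be $n$ rounds.

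We need a few conventions to state our results. The input polynomials may be dense, sparse, or given by straight-line programs, with integers written in binary. The class $\NEXP$ consists of the problems accepted in nondeterministic time $2^{N^{O(1)}}$ on inputs of length $N$, and $\coNEXP$ consists of their complements. Hardness refers to polynomial-time many-one reductions. The \emph{height} $h(P)$ of a nonzero integer, or integer polynomial, is the logarithm of the largest absolute value of its coefficients. One step uses the following assumption.

\medskip\noindent\textbf{Hypothesis $\HZ$.} \emph{There exists $\delta\in(0,1/2]$ such that no Dedekind zeta function has a zero with real part greater than $1-\delta$.}\medskip

The Generalized Riemann Hypothesis (GRH) is the case $\delta=1/2$. A proof with $\delta=1/32$ was recently announced by Cureton and Thorner (see~\cite[Section~3.1]{CGHN26}), and it would make all our results unconditional. We have not checked that proof, so we keep $\HZ$ as an explicit assumption.

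\begin{theorem}\label{theo:main}
Ax's problem is $\coNEXP$-hard. Under Hypothesis~$\HZ$, it is $\coNEXP$-complete. Both statements also hold for the problem of deciding whether there is a common zero modulo all but finitely many primes.
\end{theorem}

In particular, by the nondeterministic time hierarchy theorem, these problems are not in $\mathsf{coNP}$, and hence not in $\mathsf P$. The upper bound rests on two unconditional results. The first is a singly exponential form of Ax's reduction to one variable.

\begin{theorem}\label{theo:ax}
Suppose that $F_1,\dots,F_s$ have degree at most $d\ge1$ and height at most $h$. There exist a monic squarefree $f\in\Z[T]$ and a nonzero multiple $\Delta$ of $\disc(f)$, with
\[\deg(f)\le d^{2n}(2n)^{O(n^2)},\qquad h(f),\,h(\Delta)\le (h+1)\,d^{O(n^2)}(2n)^{O(n^3)},\]
such that the following are equivalent for every prime $p$ not dividing $\Delta$:
\begin{enumerate}
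\item the $F_i$'s have a common zero in $\F_p^n$,
\item the $F_i$'s have a common zero in $\Z_p^n$,
\item $f$ has a root in $\F_p$.
\end{enumerate}
\end{theorem}

The second deals with a single finite field, whose size may be very large.

\begin{theorem}\label{theo:Fq}
There is a Las Vegas algorithm that decides whether $s$ polynomials of degree at most $d$ in $\F_q[X_1,\dots,X_n]$ have a common zero in $\F_q^n$, in expected time $d^{O(n^3)}(2n)^{O(n^4)}(s\log q)^{O(1)}$.
\end{theorem}

Fried and Sacerdote~\cite{FrSa76} gave a primitive recursive procedure for Ax's problem. We know of no better published upper bound, and of no published lower bound beyond $\mathsf{NP}$-hardness. Haase and Mansutti~\cite{HaMa21} proved a $\coNEXP$ upper bound for a related question on \emph{linear} $p$-adic constraints. The existence of zeros modulo infinitely many primes is much easier to test. It is equivalent to solvability over $\mathbb C$, which is in the polynomial hierarchy under GRH~\cite{Koiran96}, and in the counting hierarchy unconditionally~\cite{AGS26}.

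For Theorem~\ref{theo:Fq}, the best previous bound we know that is polynomial in $\log q$ is $d^{n^{O(n)}}(s\log q)^{O(1)}$, due to Huang and Wong~\cite{HuWo99}. Kayal~\cite{Kayal06} gave a deterministic polynomial-time algorithm for fixed $n$. The equivalence of the first two items in Theorem~\ref{theo:ax} was proved by Chistov and Karpinski~\cite{ChKa97} with an integer $\Delta$ of doubly exponential height.

Our method comes from the work of Elliott and Schost~\cite{ElSc26} on equidimensional decomposition. They write the decomposition as an algorithm on Chow forms, bound the heights of the varieties it meets, and collect in one integer the primes at which some step degenerates. We apply this idea to a decomposition that detects rational points. The new ingredient is that we never compute the singular locus of the current variety $W$. Instead, we place $W$ in a possibly larger subvariety of $V$, which has local equations of low degree and is smooth at the generic point of $W$. To construct it, we compare upper and lower bounds on Hilbert functions, following Chardin and Philippon~\cite{Chardin89,ChPh99}. Similar comparisons, and similar envelopes of bounded degree, serve other purposes in~\cite{AmVi09,Walsh20}.

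\begin{remark}
Theorem~\ref{theo:main} also applies to the set of existential sentences that are true in all finite fields. It is enough to test such a sentence in prime fields, and its Boolean connectives can be turned into equations, since $zP=0$ and $z=1-yP$ force $z$ to be the truth value of $P=0$. Our lower bound holds as well for solvability modulo every \emph{integer}, but we do not prove a matching upper bound for that problem.
\end{remark}

\section{On polynomials with integer coefficients}

All constants in $O(\ )$ are absolute, except in Subsection~\ref{ssec:upper}, where they may depend on $\delta$.

\subsection{Norms}\label{ssec:norms}

For a nonzero complex polynomial $P$ in $N$ variables, let $\|P\|$ be the sum of the absolute values of its coefficients, and let $M(P)$ be its Mahler measure. We use the following standard properties; see~\cite[Section~1.6]{BoGu06}.
\begin{itemize}
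\item $M$ is multiplicative. It is at most the maximum of $|P|$ on the unit torus, which is at most $\|P\|$.
\item $M(P)$ is at least the absolute value of the leading coefficient of $P$, for any lexicographic order. Thus $M(P)\ge1$ if $P$ has integer coefficients, and $M(P)$ bounds all coefficients if $P$ is a linear form.
\item If $P$ has degree at most $e$ in each variable, then $\|P\|\le 2^{Ne}M(P)$.
\end{itemize}
Given a prime $p$, we fix an embedding $\overline\Q\subset\overline{\Q_p}$. We write $\cO$ for the valuation ring of $\overline{\Q_p}$; its residue field is $\overline{\F_p}$. The \emph{Gauss norm} of a polynomial is the largest $p$-adic absolute value of its coefficients, and it is multiplicative.

\subsection{Absolute factors and their reduction modulo $p$}

We start from Kaltofen's effective version of Noether's irreducibility forms.

\begin{fact}[{\cite[Theorem~7]{Kaltofen95}}]\label{fact:noether}
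For $e,N\ge2$, there are finitely many integer polynomials $\Phi$ in the coefficients of a polynomial $A$ of degree at most $e$ in $N$ variables, with $\deg(\Phi)$ and $\ln\|\Phi\|$ at most $(Ne)^{O(1)}$, that have the following property. Over any field, $A$ is absolutely irreducible of degree $e$ if and only if some $\Phi(A)$ is nonzero.
\end{fact}

\begin{lemma}\label{lemma:LW}
Let $A\in\F_q[U_1,\dots,U_N]$, $N\ge2$, be absolutely irreducible of degree at most $e$, with $\partial A/\partial U_1\neq0$. If $q\ge30e^5$, then $A$ has a zero in $\F_q^N$ at which $\partial A/\partial U_1$ does not vanish.
\end{lemma}
\begin{proof}
By~\cite[Theorem~5.2]{CaMa06}, $A$ has at least $q^{N-1}-e^2q^{N-3/2}-5e^{13/3}q^{N-2}$ zeros. It is coprime to $\partial A/\partial U_1$, so these two polynomials have at most $e^2q^{N-2}$ common zeros~\cite[Lemma~2.2]{CaMa06}. Our assumption gives $e^2q^{-1/2}+(5e^{13/3}+e^2)/q\le 2/5$.
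\end{proof}

\begin{lemma}\label{lemma:factors}
Let $C\in\Z[U_1,\dots,U_N]$, $N\ge2$, be irreducible over $\Q$, of degree $e$, with $\partial C/\partial U_1\ne0$. There exist a monic irreducible $f_C\in\Z[T]$ and a nonzero integer $\Delta^{\rm factor}_C$, both of height at most $(Ne)^{O(1)}(1+\ln\|C\|)$, such that:
\begin{itemize}
\item there is a Galois-equivariant bijection between the roots of $f_C$ and the absolutely irreducible factors of $C$, taken up to scalars,
\item if $p$ does not divide $\Delta_C^{\rm factor}$ and $f_C$ has a root in $\F_p$, then $C$ has an absolutely irreducible factor $A\in\Z_p[U_1,\dots,U_N]$ with a zero in $\Z_p^N$ at which $\partial A/\partial U_1$ is a unit.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a lexicographic order and write $C=\ell\, C_1\cdots C_m$, where the $C_i$'s are absolutely irreducible with leading coefficient $1$. They are distinct and form one Galois orbit. Set $A_i=\ell C_i$. At every finite place, all $C_j$'s have Gauss norm at least $1$, so the Gauss norm of $A_i$ is at most that of $C$. Hence the coefficients of $A_i$ are algebraic integers. In the same way $M(A_i)\le M(C)$, so that $\|A_i\|\le2^{Ne}\|C\|$.

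The polynomial $\prod_{i<j}(A_i-A_j)$ has degree at most $e^3$, so it is nonzero at some $\bm w\in\{0,\dots,e^3\}^N$. Then $f_C=\prod_i(T-A_i(\bm w))$ satisfies the first item.

Choose $\Phi$ in Fact~\ref{fact:noether}, for the degree of $A_1$, such that $\Phi(A_1)\ne0$; take $\Phi=1$ if $A_1$ has degree one. Choose also a monomial that occurs in $\partial A_1/\partial U_1$, and let $b_i$ be its coefficient in $\partial A_i/\partial U_1$. The number
\[\Delta_C^{\rm factor}=(30e^5)!\ \disc(f_C)\prod_{i=1}^m b_i\,\Phi(A_i)\]
is a nonzero Galois-invariant algebraic integer, so it lies in $\Z$. Both height bounds follow from the bound on $\|A_i\|$.

Suppose that $p$ does not divide $\Delta_C^{\rm factor}$. A root of $f_C$ in $\F_p$ is simple, so it lifts to a root $A_i(\bm w)$ in $\Z_p$. By the first item, $A_i$ has coefficients in $\Z_p$. Since $\Phi(A_i)$ and $b_i$ are units, and $p>30e^5$, Lemma~\ref{lemma:LW} applies to $A_i\bmod p$. Hensel's lemma lifts the resulting zero.
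\end{proof}

\section{Chow forms}

Let $\K$ be a perfect field. By a \emph{variety}, we mean a nonempty algebraic set that is defined and irreducible over $\K$. Its irreducible components over $\Kbar$, which we call \emph{geometric components}, form one Galois orbit, and its degree is the sum of their degrees. Without this adjective, components are taken over $\K$. The facts in this section are classical; see~\cite{Philippon86,JKSS04} and~\cite[Sections~3 and~4]{ElSc26}.

\subsection{Definition and first properties}

Let $Y\subset\P^n$ be a variety of dimension $r$ and degree $D$, and let $\bm U_i=(U_{i,0},\dots,U_{i,n})$, $0\le i\le r$, be blocks of indeterminates. The \emph{Chow form} $C_Y$ is the irreducible polynomial in $\K[\bm U_0,\dots,\bm U_r]$ that vanishes exactly when the $r+1$ hyperplanes with these coefficients have a common point on $Y$. It is unique up to a scalar. The Chow form of an affine variety is that of its projective closure. Over $\Q$, we always take $C_Y$ with coprime integer coefficients, and we set $\sigma(Y)=\ln\|C_Y\|$.

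\begin{fact}\label{fact:chow}
The absolutely irreducible factors of $C_Y$ are the Chow forms of the geometric components of $Y$. If the blocks are replaced by linear combinations of them, with matrix $g$, then $C_Y$ is multiplied by $\det(g)^D$. Finally, $C_Y$ is independent of $U_{r,0}$ if and only if $Y$ lies in the hyperplane at infinity.
\end{fact}

Let $\bm u=(\bm u_0,\dots,\bm u_{r-1})$ have entries in an algebraically closed extension $\L$ of $\K$. If these hyperplanes meet $Y$ in an infinite set, then $C_Y(\bm u,\bm U_r)$ is zero. Otherwise, its zeros are the hyperplanes through one of the intersection points. In both cases, we can write
\begin{equation}\label{eq:split}
C_Y(\bm u,\bm U_r)=\prod_{k=1}^D(\bm z_k\cdot\bm U_r),\qquad \bm z_k\in\L^{n+1}.
\end{equation}
If this product is nonzero, the $\bm z_k$'s are homogeneous coordinates of the intersection points, and each point occurs at least once. If it has coefficients in $\cO$, multiplicativity of the Gauss norm lets us take all $\bm z_k$'s in $\cO^{n+1}$.

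\subsection{Recovering points}

From now on, $W\subset\Kbar^n$ is an affine variety of dimension $r$ and degree $D$, with prime ideal $I(W)\subset\K[X_1,\dots,X_n]$ and function field $\K(W)$. We write $\partial_j=\partial/\partial U_{r,j}$ and $\nabla=(\partial_0,\dots,\partial_n)$, and we let $\gamma_W\in\K[\bm U_0,\dots,\bm U_{r-1}]$ be the coefficient of $U_{r,0}^D$ in $C_W$.

\begin{fact}\label{fact:generic}
Over an algebraic closure of $\K(\bm U_0,\dots,\bm U_{r-1})$, we have
\[C_W=\gamma_W\prod_{k=1}^D(U_{r,0}+U_{r,1}\xi_{k,1}+\dots+U_{r,n}\xi_{k,n}).\]
The points $\bm\xi_k$ are pairwise distinct, and a polynomial over $\K$ vanishes at any one of them if and only if it belongs to $I(W)$. In particular, $\partial_0C_W\ne0$.
\end{fact}

The next lemma is Kronecker's parametrization.

\begin{lemma}\label{lemma:kronecker}
If $C_W$ vanishes at $(\bm u,\bm u_r)$ and $\partial_0C_W$ does not, then the value there of $(\partial_1C_W/\partial_0C_W,\dots,\partial_nC_W/\partial_0C_W)$ is a point of $W$.
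\end{lemma}
\begin{proof}
Exactly one factor $\bm z_k\cdot\bm U_r$ in~\eqref{eq:split} vanishes at $\bm u_r$, so $\nabla C_W(\bm u,\bm u_r)$ is a nonzero multiple of $\bm z_k$.
\end{proof}

\subsection{The Poisson formula}

Fix $t\ge1$. For a polynomial $Q$ of degree at most $t$, let $Q^h$ be its homogenization in degree $t$. Evaluating the degree $t$ Chow form of $W$ at the coefficients of $Q$ gives the following.

\begin{fact}\label{fact:poisson}
There is a polynomial $R_{W,Q}\in\K[\bm U_0,\dots,\bm U_{r-1}]$, of degree at most $tD$ in each block, such that $R_{W,Q}(\bm u)=\prod_kQ^h(\bm z_k)$ for every factorization~\eqref{eq:split} of $C_W(\bm u,\bm U_r)$. If $Q\notin I(W)$, it is nonzero, and its irreducible factors are the Chow forms of the components of the intersection of $V(Q^h)$ with the projective closure of $W$.
\end{fact}

\section{Three operations on Chow forms}

Varieties are now represented by their Chow forms, written densely. For the first two operations below, we give a procedure over any perfect field, followed by the estimates we need over $\Q$. The third operation is built from these two.

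\subsection{Equations of bounded degree}

Let $I_t(W)$ be the space of polynomials of degree at most $t$ in $I(W)$.

\medskip\noindent{\sc Equations}
\begin{algorithmic}[1]
\Require the Chow form $C_W$, an integer $t\ge1$
\Ensure a basis of $I_t(W)$
\For{all monomials $P$ of degree at most $t$}
\State $\rho(P)\gets$ the remainder of $\gamma_W^{tD}\,P^h(\nabla C_W)$ by $C_W$, with respect to $U_{r,0}$
\EndFor
\State \Return the basis of the kernel of the $\K$-linear map $\rho$ given by Cramer's rule
\end{algorithmic}

\begin{lemma}\label{lemma:equations}
{\sc Equations} is correct and uses $(2tD)^{O(n^2)}$ operations in $\K$. Over $\Q$, it returns integer polynomials $G$ with $\ln\|G\|\le3(t+1)^n\,tD\,(1+\sigma(W))$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:generic}, $C_W$ has $D$ distinct roots as a polynomial in $U_{r,0}$. At the $k$th one, $\nabla C_W=\lambda_k(1,\bm\xi_k)$ with $\lambda_k\neq0$, so that
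\begin{equation}\label{eq:value}
P^h(\nabla C_W)=\lambda_k^t\,P(\bm\xi_k).
\end{equation}
Thus $\rho(P)=0$ if and only if $P$ is in $I(W)$. All polynomials involved have at most $(n+1)^2$ variables and partial degrees at most $(2tD)^{O(1)}$, which gives the cost.

Over $\Q$, a monomial $P$ gives $\|P^h(\nabla C_W)\|\le(D\|C_W\|)^t$. We obtain $\rho(P)$ by $tD$ steps of pseudo-division, each of which multiplies the norm by at most $2\|C_W\|$. So $\rho(P)$ has integer coefficients and norm at most $E=\exp(2tD(1+\sigma(W)))$. The matrix of $\rho$ has $\mu\le(t+1)^n$ columns, so its minors are at most $E^\mu$ in absolute value. Hence $\|G\|\le\mu E^\mu$.
\end{proof}

This procedure lets us test membership in $I(W)$. It also lets us test an inclusion $W\subset Z$ of varieties, since $Z$ is the zero-set of $I_{\deg(Z)}(Z)$~\cite[Proposition~3]{Heintz83}.

\subsection{Intersection with a hypersurface}

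The next procedure is a variant of those in~\cite{JKSS04,ElSc26}. Both resultants are taken with respect to $U_{r,0}$, with formal degrees $D$ and $tD$. If $r=0$, the output is empty.

\medskip\noindent{\sc Intersect}
\begin{algorithmic}[1]
\Require the Chow form $C_W$, a polynomial $Q\notin I(W)$ of degree at most $t$
\Ensure the Chow forms of the components of $W\cap V(Q)$
\State $R\gets\gamma_W^t\Res(C_W,Q^h(\nabla C_W))/\Res(C_W,(\partial_0C_W)^t)$
\State \Return the distinct irreducible factors of $R$ that depend on $U_{r-1,0}$
\end{algorithmic}

\begin{lemma}\label{lemma:intersect}
{\sc Intersect} is correct. The components it returns have dimension $r-1$, and their degrees add up to at most $tD$. Over $\F_q$, it has a Las Vegas implementation with expected time $(2tD)^{O(n^2)}(\log q)^{O(1)}$.
\end{lemma}
\begin{proof}
By~\eqref{eq:value}, $R=\gamma_W^t\prod_kQ(\bm\xi_k)=R_{W,Q}$. Correctness follows from Facts~\ref{fact:chow} and~\ref{fact:poisson}, and the degree bound is B\'ezout's inequality. Dense multivariate polynomials over $\F_q$ can be factored by a Las Vegas algorithm in time polynomial in their size and in $\log q$~\cite{GaKa85}.
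\end{proof}

For $W$ defined over $\Q$, we say that $\bm a\in\overline{\F_p}^n$ \emph{lifts to $W$} if it is the reduction of a point of $W$ with coordinates in $\cO$.

\begin{lemma}\label{lemma:intersectH}
Suppose that $\K=\Q$ and that $Q\notin I(W)$ has integer coefficients and degree at most $t$. There exists a nonzero integer $\Delta^{\rm intersect}_{W,Q}$ such that:
\begin{itemize}
\item its height, and $\sigma(W')$ for every component $W'$ of $W\cap V(Q)$, are at most
\[t\,\sigma(W)+D\ln\|Q\|+n(n+1)tD,\]
\item if $p$ does not divide it, then every zero of $Q\bmod p$ that lifts to $W$ also lifts to a component of $W\cap V(Q)$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $R=R_{W,Q}$. If $\bm u$ has entries in $\cO$, we can take the $\bm z_k$'s in $\cO^{n+1}$, so $R(\bm u)\in\cO$. Since the residue field of $\cO$ is infinite, the coefficients of $R$ are in $\cO$. This holds for all $p$, so they are integers. We let $\Delta^{\rm intersect}_{W,Q}$ be their GCD.

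For $\bm u$ on the complex unit torus, Subsection~\ref{ssec:norms} gives
\[\prod_k\max_j|z_{k,j}|\le M(C_W(\bm u,\bm U_r))\le\|C_W\|.\]
Hence $|R(\bm u)|$, and thus $M(R)$, is at most $\|C_W\|^t\|Q\|^D$. Any divisor of $R$ over $\Z$ has norm at most $2^{n(n+1)tD}M(R)$, which proves the first item.

For the second item, let $\bm z\in W\cap\cO^n$ reduce to a zero $\bm a$ of $Q\bmod p$. Any $r$ hyperplanes through $\bm a$ are the reduction of hyperplanes $\bm u$ through $\bm z$, with entries in $\cO$. In~\eqref{eq:split}, one of the $\bm z_k$'s is then $\lambda(1,\bm z)$ for some $\lambda\in\cO$, possibly zero, so $R(\bm u)\in Q(\bm z)\cO$. Therefore $R\bmod p$ vanishes on the linear space of all $r$-tuples of hyperplanes through $\bm a$.

Up to sign, $R$ is $\Delta^{\rm intersect}_{W,Q}$ times a product of Chow forms. Since $p$ does not divide that integer, $r$ is positive, and one of these forms $C_Y$ vanishes modulo $p$ on the whole linear space. Here $Y$ is a component of the projective intersection in Fact~\ref{fact:poisson}.

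Since $C_Y\bmod p$ is nonzero, there are $\bm v_0,\dots,\bm v_{r-1}$ in $\cO^{n+1}$ at which $C_Y$ is a unit. Acting by a matrix in ${\rm GL}_r(\cO)$, which preserves this property by Fact~\ref{fact:chow}, we may assume that $\bm v_0,\dots,\bm v_{r-2}$ pass through $\bm z$. Apply~\eqref{eq:split} to $Y$:
\[C_Y(\bm v_0,\dots,\bm v_{r-2},\bm U_{r-1})=\prod_k(\bm y_k\cdot\bm U_{r-1}),\qquad\bm y_k\in\cO^{n+1}.\]
The reduction of this product is nonzero, and it vanishes whenever $(1,\bm a)\cdot\bm U_{r-1}$ does. So some $\bm y_k$ reduces to a nonzero multiple of $(1,\bm a)$. Dividing $\bm y_k$ by its first coordinate gives an affine point of $Y$ that lifts $\bm a$.
\end{proof}

\subsection{Smooth envelopes}

This is the operation that keeps degrees singly exponential. We first show that a component of a set defined in degree $t$ has reduced local equations of degree $O(n^3t)$, whatever its multiplicity. The starting point is a known consequence of the duality of Scheja and Storch~\cite{ScSt75}, whose proof we recall.

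\begin{lemma}\label{lemma:bezoutian}
Let $k$ be a field, and let $H_1,\dots,H_c\in k[Y_1,\dots,Y_c]$ have degree at most $t$. Suppose that a maximal ideal $\mathfrak m$ is a minimal prime of $\langle H_1,\dots,H_c\rangle$. Then $A=k[\bm Y]_{\mathfrak m}/\langle H_1,\dots,H_c\rangle$ is spanned over $k$ by monomials of degree at most $c(t-1)$.
\end{lemma}
\begin{proof}
Extend scalars to the algebraic closure. Then $A$ is a quotient of $k[\bm Y]$, namely a product of local algebras at isolated zeros of the $H_i$'s. Write
\[H_i(\bm Y)-H_i(\bm Y')=\sum_jg_{i,j}(\bm Y,\bm Y')(Y_j-Y'_j),\qquad\deg(g_{i,j})\le t-1,\]
and let $\beta$ be the image of $\det(g_{i,j})$ in $A\otimes_kA$. By Cramer's rule, $(Y_j-Y_j')\beta=0$ for all $j$. It follows that the map $\theta:A^*\to A$, $\lambda\mapsto(1\otimes\lambda)(\beta)$, is $A$-linear. Its values are classes of polynomials of degree at most $c(t-1)$, so it suffices to show that $\theta$ is injective.

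If it is not, its kernel contains a simple submodule of $A^*$, hence the evaluation at one of the zeros $\bm z$. The image of this linear form is $\det(g_{i,j}(\bm Y,\bm z))$. This is the determinant of a matrix that expresses the regular sequence $(H_i)$ in terms of the local parameters $(Y_j-z_j)$. By Wiebe's theorem~\cite{Wiebe69}, such a determinant generates the socle of the local algebra at $\bm z$. So it is nonzero, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:reduced}
Let $Z$ be a component, of codimension $c$, of an algebraic set defined over $\K$ by polynomials of degree at most $t\ge1$, and set $\nu=2n^3t$. Then the gradients of the elements of $I_\nu(Z)$ span a space of dimension $c$ over $\K(Z)$.
\end{lemma}
\begin{proof}
The dimension is at most $c$, so we may assume $c\ge1$. Write $r=n-c$ and $D=\deg(Z)$. We may also assume that $\K$ is infinite, by adjoining an indeterminate. This keeps $Z$ irreducible and geometrically reduced, which is all we use.

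Take $c$ generic linear combinations $H_1,\dots,H_c$ of the given equations, so that $Z$ is a component of $V(H_1,\dots,H_c)$. Choose generic linear coordinates $(x_1,\dots,x_r,Y_1,\dots,Y_c)$, so that $\K(Z)$ is separable of degree $D$ over $k=\K(x_1,\dots,x_r)$. The ideal $\mathfrak m=I(Z)\,k[\bm Y]$ is maximal, with residue field $\K(Z)$, and $k[\bm Y]/\mathfrak m^2$ has dimension $(c+1)D$ over $k$. By separability, an element of $\mathfrak m$ lies in $\mathfrak m^2$ if and only if all its derivatives $\partial/\partial Y_j$ lie in $\mathfrak m$.

Apply Lemma~\ref{lemma:bezoutian} to $H_1^2,\dots,H_c^2$, which belong to $\mathfrak m^2$. It shows that $k[\bm Y]/\mathfrak m^2$ has a basis of monomials of degree at most $m=2ct$; note that $m\le\nu$. Let $E$ be the $\K$-span of the products of these monomials by the monomials in $x_1,\dots,x_r$ of degree at most $\nu-m$. The elements of $E$ have degree at most $\nu$, and
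\[E\cap\mathfrak m^2=0,\qquad\dim E=(c+1)D\binom{\nu-m+r}{r}.\]
Let $B$ be the space of polynomials of degree at most $\nu$, taken modulo $I_\nu(Z)$. Chardin's bound on the Hilbert function of a geometrically reduced variety~\cite{Chardin89} states that $\dim B\le D\binom{\nu+r}{r}$.

Suppose that the lemma fails. Then there is a nontrivial relation $\sum_j\lambda_j\,\partial P/\partial Y_j=0$ in $\K(Z)$, valid for all $P\in I_\nu(Z)$, say with $\lambda_c\ne0$. Consider the linear map
\[E\to B^c,\qquad P\mapsto(P,\ \partial P/\partial Y_1,\dots,\partial P/\partial Y_{c-1}).\]
An element of its kernel lies in $I_\nu(Z)$, and the relation shows that its derivative in $Y_c$ also vanishes on $Z$. It thus lies in $\mathfrak m^2$, and so it is zero. Hence $\dim E\le c\dim B$, which gives
\[\frac c{c+1}\ \ge\ \binom{\nu-m+r}{r}\Big/\binom{\nu+r}r\ =\ \prod_{i=1}^r\Big(1-\frac m{\nu+i}\Big)\ \ge\ 1-\frac{rm}\nu.\]
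Therefore $\nu\le2c(c+1)rt\le n^3t/2$, a contradiction.
\end{proof}

Now let $V=V(F_1,\dots,F_s)$, with the $F_i$'s of degree at most $d$ over $\K$, and set
\[t_j=(2n^4)^j\,d,\qquad\tau=n\,t_{n+1}=d\,(2n)^{O(n)}.\]

\begin{definition}
A \emph{smooth envelope} of a variety $W\subset V$ is a triple $(Z,\bm G,J)$, where
\begin{itemize}
\item $Z$ is a variety of some codimension $c$, with $W\subset Z\subset V$,
\item $\bm G=(G_1,\dots,G_c)$ has degree at most $t_{n+1}$, and $Z$ is a component of $V(\bm G)$,
\item $J$ is a $c\times c$ minor of the Jacobian matrix of $\bm G$, and $J\notin I(W)$.
\end{itemize}
\end{definition}

In particular $\deg(J)\le\tau$, whatever the degree of $W$. If $c=0$, we take $J=1$.

\medskip\noindent{\sc Envelope}
\begin{algorithmic}[1]
\Require $F_1,\dots,F_s$ and the Chow form of a variety $W\subset V$
\Ensure a smooth envelope of $W$
\For{$j=1,\dots,n+1$}
\State $\bm G\gets$ a maximal subfamily of $\textsc{Equations}(W,t_j)$ with gradients independent over $\K(W)$
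\State $J\gets$ a maximal minor of the Jacobian matrix of $\bm G$ that is not in $I(W)$
\State $Z\gets\Kbar^n$
\For{$G$ in $\bm G$}
\State $Z\gets$ the component in $\textsc{Intersect}(Z,G)$ that contains $W$
\EndFor
\If{$F_1,\dots,F_s$ are in $I(Z)$} \Return $(Z,\bm G,J)$
\EndIf
\EndFor
\end{algorithmic}

\begin{proposition}\label{prop:envelope}
{\sc Envelope} returns a smooth envelope of $W$. All varieties $Z$ it computes have degree at most $\tau^n$.
\end{proposition}
\begin{proof}
By the Jacobian criterion, $V(G_1,\dots,G_i)$ is smooth of codimension $i$ at the generic point of $W$, so exactly one of its components contains $W$. By induction on $i$, this is the variety obtained after $i$ steps of the inner loop, and each intersection is proper. So the procedure is well-defined, any output is a smooth envelope, and Lemma~\ref{lemma:intersect} gives the degree bound. It remains to show that the final test succeeds for some $j$.

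Let $r_j$ be the largest dimension of a component of $V(I_{t_j}(W))$ that contains $W$. Since $n\ge r_0\ge\dots\ge r_{n+1}\ge0$, we have $r_{j-1}=r_j$ for some $j$ in $1,\dots,n+1$. Let $Z'$ be a component of $V(I_{t_j}(W))$ of dimension $r_j$ that contains $W$, and set $c=n-r_j$. The inclusions $W\subset Z'\subset V(I_{t_j}(W))$ give
\begin{equation}\label{eq:same}
I_{t_j}(Z')=I_{t_j}(W).
\end{equation}
In particular, the $F_i$'s vanish on $Z'$.

Because $r_{j-1}=r_j$, $Z'$ is also a component of $V(I_{t_{j-1}}(W))$. Lemma~\ref{lemma:reduced} gives $c$ elements of $I(Z')$, of degree at most $2n^3t_{j-1}$, with a $c\times c$ Jacobian minor outside $I(Z')$. This minor has degree at most $t_j$, so by~\eqref{eq:same} it is not in $I(W)$ either. Thus the gradients of $I_{t_j}(W)$ have rank at least $c$ over $\K(W)$. The rank is at most $c$, since these polynomials vanish on $Z'$.

At step $j$, the family $\bm G$ therefore has $c$ elements, and $Z'\subset V(\bm G)$. The component $Z$ of $V(\bm G)$ through $W$ contains $Z'$ and has the same dimension. Hence $Z=Z'$, and the test succeeds.
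\end{proof}

\section{The covering algorithm}

\subsection{Geometric description}

We build a tree of varieties by repeated intersections. The envelopes supply the polynomials we cut with, but the recursion continues inside $W$ and not inside $Z$.

\medskip\noindent{\sc Cover}
\begin{algorithmic}[1]
\Require $F_1,\dots,F_s$
\Ensure a family $\mathcal Z$ of subvarieties of $V$
\State $\mathcal W_0\gets\{\Kbar^n\}$, with Chow form $\det(\bm U_0,\dots,\bm U_n)$; the other $\mathcal W_i$'s and $\mathcal Z$ are empty
\For{$i=0,\dots,n$ and $W$ in $\mathcal W_i$}
\If{some $F_k$ is not in $I(W)$}
\State $Q_W\gets F_k$
\Else
\State $(Z_W,\bm G_W,J_W)\gets\textsc{Envelope}(W)$
\State $Q_W\gets J_W$, and add $Z_W$ to $\mathcal Z$
\EndIf
\State add $\textsc{Intersect}(W,Q_W)$ to $\mathcal W_{i+1}$
\EndFor
\State \Return $\mathcal Z$
\end{algorithmic}

We call the elements of the $\mathcal W_i$'s the \emph{nodes}. All intersections are computed with $t=\tau$.

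\begin{lemma}\label{lemma:cover}
There are at most $2\tau^n$ nodes, each of degree at most $\tau^n$. Every point $\bm a$ of $V$ lies on a node $W\subset V$ with $J_W(\bm a)\ne0$, and exactly one geometric component of $Z_W$ contains $\bm a$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:intersect}, the nodes in $\mathcal W_i$ have dimension $n-i$ and total degree at most $\tau^i$. Let $W$ be a node of least dimension that contains $\bm a$. Then $Q_W(\bm a)\ne0$, so $Q_W$ is not one of the $F_k$'s, and $Q_W=J_W$. Hence $V(\bm G_W)$ is smooth at $\bm a$, and only one of its geometric components passes through $\bm a$.
\end{proof}

\subsection{Finite fields}

\begin{proof}[Proof of Theorem~\ref{theo:Fq}]
Set $e=(n+1)\tau^n$; this bounds the total degree of all our Chow forms. If $q<30e^5$, we try all $q^n\le\tau^{O(n^2)}$ points. Otherwise, we run {\sc Cover} over $\F_q$. We claim that $V$ has a point in $\F_q^n$ if and only if some $Z\in\mathcal Z$ is absolutely irreducible.

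Given such a point, take $W$ as in Lemma~\ref{lemma:cover}. The geometric component of $Z_W$ through this point is fixed by the Frobenius map, so it is the only geometric component. Conversely, if $Z$ is absolutely irreducible, so is $C_Z$, and $\partial_0C_Z\neq0$ by Fact~\ref{fact:generic}. Lemmas~\ref{lemma:LW} and~\ref{lemma:kronecker} then give a point of $Z\subset V$ in $\F_q^n$.

To test absolute irreducibility, we factor $C_Z$ over $\F_{q^m}$ for all $m\le\deg(Z)$. In {\sc Envelope}, we select $\bm G$ greedily, testing minors for membership in $I(W)$. Altogether, we make at most $s\,\tau^{O(n)}$ calls to {\sc Equations} and {\sc Intersect}, all with $t,D\le\tau^n$. By Lemmas~\ref{lemma:equations} and~\ref{lemma:intersect}, the expected time is $\tau^{O(n^3)}(s\log q)^{O(1)}$.
\end{proof}

\subsection{Reduction of the cover modulo $p$}

We now take the $F_i$'s with integer coefficients, and run {\sc Cover} over $\Q$. For $Z\in\mathcal Z$ of dimension $r$, we apply Lemma~\ref{lemma:factors} to $C_Z$, with $U_{r,0}$ as first variable. Let $f$ be the product of the distinct polynomials $f_{C_Z}$, and set
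\[\Delta=\disc(f)\ \prod_{W\text{ node}}\Delta^{\rm intersect}_{W,Q_W}\ \prod_{Z\in\mathcal Z}\Delta^{\rm factor}_{C_Z}.\]
If $\mathcal Z$ is empty, then $f=1$ and we put $\disc(f)=1$. The polynomial $f$ is monic and squarefree, so $\Delta$ is nonzero.

\begin{proposition}\label{prop:modp}
If $p$ does not divide $\Delta$, the three properties in Theorem~\ref{theo:ax} are equivalent.
\end{proposition}
\begin{proof}
It is clear that (2) implies (1).

Assume (3), so that some $f_{C_Z}$ has a root in $\F_p$. Lemma~\ref{lemma:factors} gives a Chow form $A$ of a geometric component of $Z$, with coefficients in $\Z_p$, and a zero of $A$ over $\Z_p$ at which $\partial_0A$ is a unit. By Lemma~\ref{lemma:kronecker}, this component has a point in $\Z_p^n$. Since $Z\subset V$, we get (2).

Assume (1), and let $\bm a\in\F_p^n$ be a common zero. It lifts to the root of the tree; let $W$ be a node of least dimension to which it lifts. By Lemma~\ref{lemma:intersectH}, $Q_W(\bm a)\ne0$, so $Q_W=J_W$. We thus have a point $\bm z\in Z_W\cap\cO^n$ that reduces to $\bm a$, with $J_W(\bm z)$ a unit. Let $Z_1$ be a geometric component of $Z_W$ through $\bm z$. We show that it is defined over $\Q_p$.

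Let $\L$ be a finite Galois extension of $\Q_p$ over which $\bm z$ and all geometric components of $V(\bm G_W)$ are defined, and let $\cO_\L$ be its valuation ring. The scheme
\[\mathcal X={\rm Spec}\ \cO_\L[X_1,\dots,X_n,1/J_W]/\langle\bm G_W\rangle\]
is smooth over $\cO_\L$, hence regular, so its irreducible components are pairwise disjoint. By flatness, they are the closures of the geometric components of $V(\bm G_W)\setminus V(J_W)$. For $g\in{\rm Gal}(\L/\Q_p)$, the points $\bm z$ and $g(\bm z)$ of $\mathcal X(\cO_\L)$ have the same reduction, because $\bm a$ is in $\F_p^n$. So the closures of $Z_1$ and $g(Z_1)$ meet, and $g(Z_1)=Z_1$.

By the first item of Lemma~\ref{lemma:factors}, $f$ has a root in $\Q_p$. Since $f$ is monic, this root is in $\Z_p$, and we get (3).
\end{proof}

\subsection{Height bounds}

\begin{proof}[Proof of Theorem~\ref{theo:ax}]
Only the bounds on $f$ and $\Delta$ remain to be proved. The degree of $f_{C_Z}$ is the number of geometric components of $Z$, so $\deg(f)\le2\tau^{2n}$.

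Let $W$ be a node, and suppose that $S\ge1+\max(h,\sigma(W))$. We have $\ln\|F_k\|\le h+n\ln(d+1)$. When $W\subset V$, Lemma~\ref{lemma:equations} gives $\ln\|G\|\le\tau^{O(n)}S$ for all $G$ in $\bm G_W$, and $\|J_W\|\le n!\prod_{G\in\bm G_W}(\tau\|G\|)$. In both cases,
\[\ln\|Q_W\|\le\tau^{O(n)}S.\]
By Lemma~\ref{lemma:intersectH}, a bound of the same form holds for $h(\Delta^{\rm intersect}_{W,Q_W})$, and for $\sigma(W')$ when $W'$ is a component of $W\cap V(Q_W)$.

At the root, $\sigma=\ln((n+1)!)$, and the tree has depth at most $n$. So all these quantities are at most $\tau^{O(n^2)}(h+1)$. Each $Z_W$ is obtained from the root by at most $n$ intersections with elements of $\bm G_W$. By Lemma~\ref{lemma:intersectH} again, $\sigma(Z_W)\le\tau^{O(n^2)}(h+1)$. Lemma~\ref{lemma:factors} then gives a bound of this form for the heights of $f_{C_Z}$ and $\Delta_{C_Z}^{\rm factor}$.

Taking products of at most $2\tau^n$ factors, and then the discriminant of $f$, multiplies these bounds by at most $\tau^{O(n)}$. Since $\tau=d\,(2n)^{O(n)}$, the theorem follows.
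\end{proof}

\subsection{The upper bound in the main theorem}\label{ssec:upper}

Hypothesis~$\HZ$ is used only in the following standard lemma; see~\cite[Section~3.1]{CGHN26} for a similar use.

\begin{lemma}\label{lemma:cheb}
Assume Hypothesis~$\HZ$. Let $L/\Q$ be Galois, of degree $n_L$ and discriminant $d_L$, and set $\lambda=n_L+\ln|d_L|$. For every conjugacy class $\mathcal C$ of its Galois group and every $y\ge2$, there is an unramified prime $p$ with Frobenius class $\mathcal C$ and $y<p\le(\lambda y)^{O(1)}$.
\end{lemma}
\begin{proof}
Let $\psi_{\mathcal C}(x)$ be the sum of $\ln p$ over the powers $p^m\le x$ of unramified primes with ${\rm Frob}_p^m\in\mathcal C$. For $x\ge2$, the explicit formula of Lagarias and Odlyzko~\cite[Theorem~7.1]{LaOd77}, truncated at height $x$, gives
\[\Big|\psi_{\mathcal C}(x)-\frac{|\mathcal C|}{n_L}x\Big|\le\sum_{|{\rm Im}\,\rho|<x}\frac{x^{{\rm Re}\,\rho}+1}{|\rho|}+O(\lambda\ln^2x),\]
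where $\rho$ runs over the nontrivial zeros of $\zeta_L$. There are $O(\lambda\ln(|t|+2))$ such zeros with $|{\rm Im}\,\rho-t|\le1$~\cite[Lemma~5.4]{LaOd77}. By $\HZ$ and the functional equation, they satisfy $\delta\le{\rm Re}\,\rho\le1-\delta$. The right-hand side is therefore $O(\lambda x^{1-\delta}\ln^2x)$.

The primes up to $y$ and the proper prime powers contribute $O(y+\sqrt x)$ to $\psi_{\mathcal C}(x)$. The main term is at least $x/\lambda$, and it exceeds all the others when $x$ is a large enough fixed power of $\lambda y$.
\end{proof}

\begin{proposition}\label{prop:upper}
Under Hypothesis~$\HZ$, both problems in Theorem~\ref{theo:main} are in $\coNEXP$.
\end{proposition}
\begin{proof}
Write the input as a straight-line program and introduce one variable per instruction. This gives a quadratic system of polynomial size, solvable in the same rings. From the input length $N$, we can thus compute an integer $H\le2^{N^{O(1)}}$ that bounds $\deg(f)$ and $h(\Delta)$ in Theorem~\ref{theo:ax}. Call a prime an \emph{obstruction} if the system has no zero modulo that prime.

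Let $L$ be the splitting field of $f$. It has degree $n_L\le H!$, and all its ramified primes divide $\Delta$. By~\cite[Proposition~6]{Serre81}, $\ln|d_L|\le n_L(\ln|\Delta|+\ln n_L)$, so that $\ln\lambda\in O(H^2)$.

A prime $p>3^H$ does not divide $\Delta$. By Theorem~\ref{theo:ax}, it is an obstruction if and only if its Frobenius elements fix no root of $f$. If there is one such obstruction, Lemma~\ref{lemma:cheb} shows that there are infinitely many, including one greater than $3^H$ with $O(H^2)$ bits. Consequently:
\begin{itemize}
\item there is an obstruction if and only if there is one with $O(H^2)$ bits,
\item there are infinitely many if and only if there is one with $O(H^2)$ bits that exceeds $3^H$.
\end{itemize}
A nondeterministic machine guesses such an integer $p$, checks that it is prime~\cite{AKS04}, and runs the algorithm of Theorem~\ref{theo:Fq} over $\F_p$, guessing its random bits. That algorithm never errs, and some run ends within its expected time, which is $2^{N^{O(1)}}$. So the complements of both problems are in $\NEXP$.
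\end{proof}

\section{The lower bound}

We store an exponentially long truth assignment in the Legendre symbols of a single prime. The use of power residues as independent bits is familiar from the model theory of finite fields~\cite{Duret80}.

We reduce from \textsc{Succinct-3Sat}, which is $\NEXP$-complete~\cite{PaYa86}. An instance describes a formula $\varphi$ in variables $x_0,\dots,x_{2^k-1}$, with values in $\{1,-1\}$. It consists of a Boolean circuit which, given a clause number $j$, returns the indices and signs of the $j$th clause
\[(x_{i_1}=\varepsilon_1)\ \vee\ (x_{i_2}=\varepsilon_2)\ \vee\ (x_{i_3}=\varepsilon_3).\]

\begin{proposition}\label{prop:lower}
From such a circuit, one can compute in polynomial time a system of integer polynomials of degree at most $6$ such that:
\begin{itemize}
\item if $\varphi$ is unsatisfiable, the system has a zero modulo every positive integer,
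\item if $\varphi$ is satisfiable, the system has no zero modulo infinitely many primes.
\end{itemize}
\end{proposition}
\begin{proof}
Define the \emph{index} of a prime $\ell\equiv1\pmod 4$ as the remainder of $(\ell-1)/4$ modulo $2^k$. By Linnik's theorem~\cite{Linnik44}, the least prime in an invertible class modulo $2^{k+2}$ is less than $2^m$, where $m=\kappa(k+2)$ for an absolute integer constant $\kappa$. Let $\mathcal L$ be the set of primes $\ell<2^m$ with $\ell\equiv1\pmod 4$. Then every $i<2^k$ is the index of an element of $\mathcal L$.

Primality is decidable in polynomial time~\cite{AKS04}, so we can build in polynomial time a circuit $\Gamma$, made of NAND gates, with the following behavior. Its inputs are a clause number $j$, three $m$-bit integers $\ell_1,\ell_2,\ell_3$, and three bits $e_1,e_2,e_3$. It accepts if and only if $\ell_1,\ell_2,\ell_3$ are in $\mathcal L$, their indices are those of the $j$th clause, and the signs of that clause are $\varepsilon_\alpha=1-2e_\alpha$.

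Introduce one variable per wire of $\Gamma$, and three more variables $y_1,y_2,y_3$. Let $\Sigma$ consist of the equations $b^2=b$ for each input $b$, $c=1-ab$ for each gate with inputs $a,b$ and output $c$, $c=1$ for the output of $\Gamma$, and
\begin{equation}\label{eq:squares}
y_\alpha^2=-(1-2e_\alpha)\,\ell_\alpha,\qquad\alpha=1,2,3,
\end{equation}
where $\ell_\alpha$ is written as a linear form in its bits. Over any integral domain, the solutions of the equations other than~\eqref{eq:squares} are exactly the accepting computations of $\Gamma$. If $p\equiv3\pmod4$ and $\ell_\alpha\in\mathcal L$, then equation~\eqref{eq:squares} is solvable, in $\F_p$ or equivalently in $\Z_p$, if and only if $\left(\frac{\ell_\alpha}p\right)=-\varepsilon_\alpha$.

Our system is obtained by multiplying every polynomial of $\Sigma$ by $(w^2+1)(w^2+w+2)$, where $w$ is a new variable.

Suppose that $\varphi$ is unsatisfiable. If $p\equiv1\pmod4$, then $w^2+1$ has a root in $\Z_p$, and if $p=2$, then $w^2+w+2$ does. If $p\equiv3\pmod4$, choose for each $i$ a prime $\ell\in\mathcal L$ of index $i$, and set $x_i=\left(\frac\ell p\right)$. This assignment falsifies some clause. That clause, with the three chosen primes, gives a solution of $\Sigma$ over $\Z_p$. So the system has a zero over every $\Z_p$, and the Chinese Remainder Theorem gives the first item.

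Suppose now that $(x_i)$ satisfies $\varphi$. The numbers $-1$, $-7$ and the elements of $\mathcal L$ are independent modulo squares. By quadratic reciprocity and Dirichlet's theorem, there are infinitely many odd primes $p$ with
\[\Big(\frac{-1}p\Big)=\Big(\frac{-7}p\Big)=-1,\qquad\Big(\frac\ell p\Big)=x_i\ \text{ for all $i$ and all $\ell\in\mathcal L$ of index $i$}.\]
Modulo such a prime, $(w^2+1)(w^2+w+2)$ has no root, and a solution of $\Sigma$ would exhibit a clause falsified by $(x_i)$. This gives the second item.
\end{proof}

Proposition~\ref{prop:lower} shows that solvability modulo every prime, modulo all but finitely many primes, and modulo every integer are all $\coNEXP$-hard. With Proposition~\ref{prop:upper}, this completes the proof of Theorem~\ref{theo:main}.

\end{document}
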